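\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\newcommand{\la}{\lambda}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}
\title[The largest eigenvalue of the SYK model]{The largest eigenvalue of the SYK model:\\ Fluctuation exponent and concentration of measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the fluctuations of the ground state energy of the Gaussian SYK model with $n$ Majorana fermions and quartic interaction. When the model is normalized so that its largest eigenvalue is of order $\sqrt n$, we prove that the variance of this eigenvalue lies between $cn^{-3}$ and $Cn^{-3}\ln^4 n$. The previous upper bound was $C/n$. We also prove a \emph{concentration of measure theorem} on the new scale. Both results come from the \emph{absence of spin glass order at zero temperature}: in every ground state, the four-point Edwards--Anderson parameter is as small as the energy allows, up to a logarithmic factor.
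\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the largest eigenvalue $\lm$ of the quartic Gaussian SYK model \cite{K,MS,SY}
\begin{equation}\label{syk}
H=\binom n4^{-1/2}\sum_{R\in I_n}J_R\Psi_R,\qquad \Psi_R:=-\psi_{i_1}\psi_{i_2}\psi_{i_3}\psi_{i_4}.
\end{equation}
Here $n$ is even, $I_n$ consists of the sets $R=\{i_1<i_2<i_3<i_4\}\subset\{1,\dots,n\}$, and the $J_R$ are independent standard Gaussian variables. The Majorana fermions $\psi_i$ are Hermitian matrices of size $2^{n/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. Since $H$ and $-H$ have the same law, $-\lm$ is distributed as the ground state energy, and we call the top eigenvectors ground states. A \emph{state} is a matrix $\rho\ge0$ with $\Tr\rho=1$.

We first recall what is known. Feng, Tian and Wei proved a law of large numbers \cite{FTW1}, a central limit theorem \cite{FTW2} and a concentration of measure theorem \cite{FTW3} for the empirical measure of the eigenvalues. In \cite{FTW1} they also showed $\e\lm\le\sqrt{n\ln2}$, and asked for the location of the spectral edge and for its fine structure. A lower bound of order $\sqrt n$ is due to Hastings and O'Donnell \cite{HO}. The location is now known: He \cite[Theorem 1.3]{He} proved that
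\begin{equation}\label{he}
\lm/\sqrt n\to\kappa\quad\text{almost surely},
\end{equation}
where $\kappa\approx0.325$ is given by the Schwinger--Dyson equation. See \cite{BKM} for growing interaction order and \cite{GPSZ} for the free energy at high temperature.

Much less is known about fluctuations. The concentration theorem of \cite{FTW3} rests on a Lipschitz estimate. The corresponding estimate for $\lm$ is
\begin{equation}\label{comm}
\sum_{R\in I_n}(\Tr\rho\Psi_R)^2\le Cn^2\quad\text{for every state }\rho,
\end{equation}
see Anschuetz, Chen, Kiani and King \cite{ACKK} and \cite[Lemma 2.1]{He}. It gives $\Var\lm\le C/n$, which is the best bound we know of. As \eqref{comm} is attained, a global Lipschitz estimate can give nothing better. At high temperature the free energy satisfies a central limit theorem \cite{KNNS}, but the free energy at a fixed temperature determines $\lm$ only up to an error of order $\sqrt n$. In physics, Gur-Ari, Mahajan and Vaezi \cite{GMV} argued that the model has no spin glass phase down to zero temperature, and found numerically that the ground state energy is Gaussian.

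Below, $n$ is even and sufficiently large, $C,c>0$ are universal constants, and $a\lesssim b$ means $a\le Cb$.

\subsection{Fluctuations of the largest eigenvalue}
Our main result is that $\lm$ fluctuates on the scale $n^{-3/2+o(1)}$.

\begin{thm}\label{var}
The largest eigenvalue of \eqref{syk} satisfies
$$\frac{12\kappa^2+o(1)}{n^3}\le\Var\lm\le\frac{C\ln^4n}{n^3}.$$
\end{thm}

The lower bound is elementary: it is the variance produced by the length $|J|$ of the vector of couplings. The content of the theorem is that all the other $\binom n4-1$ degrees of freedom together increase this variance by at most a logarithmic factor. In particular $\lm$ is superconcentrated in the sense of \cite{Cha}. In the normalization used in physics, the ground state energy is of order $n$ and its standard deviation is $n^{-1+o(1)}$. This is the width of the window in which the Schwarzian density of states is expected, see \cite[\S1.4]{FTW1}.

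The tails are Gaussian on the same scale.

\begin{thm}\label{cmt}
For $0\le t\le n^{-3/4}$,
$$c\exp(-Cn^3t^2)\le\pr\big(|\lm-\e\lm|\ge t\big)\le C\exp\Big(-\frac{cn^3t^2}{\ln^4n}\Big).$$
\end{thm}

We expect that the logarithms can be removed and that $n^{3/2}(\lm-\e\lm)$ tends to a Gaussian variable of variance $12\kappa^2$. We do not prove this, and we do not treat interactions of order higher than four.

\subsection{Absence of spin glass order}
The two-point and four-point functions of a state $\rho$ are the real vectors
$$\gamma(\rho)=(\Tr\rho\, i\psi_j\psi_k)_{j<k},\qquad m(\rho)=(\Tr\rho\Psi_R)_{R\in I_n}.$$
We write $|\cdot|$ for the Euclidean norm. Up to normalization, $|\gamma|^2$ and $|m|^2$ are Edwards--Anderson parameters, and the first is the one examined in \cite{GMV}. For general states they can be of order $n$ and $n^2$.

\begin{thm}\label{order}
With probability at least $1-C\exp(-cn^{3/2}/\ln^4n)$, every state $\rho$ satisfies
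$$|m(\rho)|^2\le Cn\ln^4n\,\big(1+n^{3/4}e(\rho)\big)^{4/5},\qquad
|\gamma(\rho)|^2\le C\sqrt n\ln^2n\,\big(1+n^{3/4}e(\rho)\big)^{2/5},$$
where $e(\rho):=\lm-\Tr\rho H$.
\end{thm}

Thus $|m|^2\le Cn\ln^4n$ in every ground state, and also in the Gibbs states proportional to $e^{\beta\sqrt nH}$ for all $\beta\ge n^{5/4}$. This is optimal up to the logarithm. Indeed, $|J|\lesssim n^2$ with high probability, and then the Cauchy--Schwarz inequality forces $|m(\rho)|^2\gtrsim n$ whenever $\Tr\rho H\gtrsim\sqrt n$. The vector $m$ of the ground state is proportional to the gradient of $\lm$ in $J$, which links Theorem \ref{order} to Theorems \ref{var} and \ref{cmt}.

\subsection{The two main steps}
In the proofs we use an energy of order $n$. Let
$$A(U)=\sum_{R\in I_n}U_R\Psi_R,\qquad B(\om)=i\sum_{j<k}\om_{jk}\psi_j\psi_k,\qquad g=n^{-3/2}J,$$
where $\om$ is a real antisymmetric matrix. Then
\begin{equation}\label{scale}
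A(g)=\sigma_nH,\qquad \sigma_n^2=n^{-3}\binom n4\sim\frac n{24}.
\end{equation}
We write $\la(\cdot)$ for the largest eigenvalue and $\|\cdot\|$ for the operator norm. A vector $U=(U_R)$, extended antisymmetrically, is also a symmetric matrix $(U_{ijkl})$ with rows $i<j$ and columns $k<l$. This applies to $g$ and to $m(\rho)$. For a universal constant $C_0$ we have (see \S\ref{nota})
\begin{equation}\label{gnorm}
\e\|g\|\lesssim n^{-1/2},\qquad \pr(\|g\|>C_0n^{-1/2})\le e^{-n^2}.
\end{equation}

We will see that $|m|^2$ can be much larger than $n$ only if the matrix $m$ has large eigenvalues. The first step is deterministic. It converts large eigenvalues of $m$ into a large two-point function, at a controlled cost in energy.

\begin{prop}\label{convert}
There is a universal $L_0\ge20$ with the following property. Suppose $\|g\|\le C_0n^{-1/2}$, $L\ge L_0$ and $z\ge L_0/L^2$. Then for every state $\rho$ there is a state $\rho'$ with
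$$\Tr\rho A(g)+z\Tr(m(\rho)-L)_+\le\Tr\rho'A(g)+4z|\gamma(\rho')|^2.$$
\end{prop}

The second step shows that a large two-point function is expensive. It bounds the response of the ground state energy to a quadratic field,
$$\Delta(\om):=\e\la\big(A(g)+B(\om)\big)-\e\la\big(A(g)\big).$$

\begin{prop}\label{response}
Let $r$ be an integer with $\sqrt n\le r\le n/2$. If $\om$ has rank at most $2r$, then
$$\Delta(\om)\le C\sqrt{r/n}\,\big(1+n\|\om\|^{4/3}\big).$$
\end{prop}

The additive error here is bounded, although the energies are of order $n$. The idea is the following. Gaussian integration by parts bounds the response to a random \emph{quartic} field, even at zero temperature. The square of a quadratic field is quartic, so a strong response to the former should force a strong response to the latter. To make this rigorous, we replace the entries of the quadratic field by quantum oscillators, and use products of two annihilation operators to build trial vectors. The Schwinger--Dyson equation is not used, and \eqref{he} enters only the lower bounds.

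We will use three standard facts about a standard Gaussian vector $J$; see \cite{Led}. If $F$ is $L$-Lipschitz, then
\begin{equation}\label{gauss}
\pr(F-\e F\ge t)\le e^{-t^2/(2L^2)},\qquad \Var F\le\e|\nabla F|^2.
\end{equation}
By Talagrand's transport inequality \cite{Tal}, for each event $\mathcal A$ one can couple $J$ with a vector $J'$, distributed as $J$ conditioned on $\mathcal A$, so that
\begin{equation}\label{t2}
\e|J-J'|^2\le2\ln(1/\pr(\mathcal A)).
\end{equation}

\section{Correlations of an arbitrary state}\label{alg}
We first describe the four-point function of an arbitrary state. From this description we derive some norm estimates and then Proposition \ref{convert}.

\subsection{Notations and basic properties}\label{nota}
Let $\Lambda^k=\Lambda^k\R^n$, with orthonormal basis $e_{i_1}\wedge\dots\wedge e_{i_k}$, $i_1<\dots<i_k$. For $U\in\Lambda^k$ and $v\in\R^n$, define $U_v\in\Lambda^{k-1}$ by $\ip{U_v,y}=\ip{U,v\wedge y}$, and let $U_j=U_{e_j}$. Then $\sum_j|U_j|^2=k|U|^2$.

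We identify $\om\in\Lambda^2$ with an antisymmetric matrix, so that $\om_v=-\om v$ and $\|\om\|_{H.S.}^2=2|\om|^2$. In a suitable orthonormal basis,
\begin{equation}\label{normal}
\om=\sum_{a\le n/2}s_a\,v_a\wedge w_a,\qquad \|\om\|=s_1\ge s_2\ge\dots\ge0.
\end{equation}
An element $U\in\Lambda^4$ acts on $\Lambda^2$ by $\ip{\eta,U\om}=\ip{U,\eta\wedge\om}$; this is the matrix of the introduction. The wedge product $\Lambda^2\otimes\Lambda^2\to\Lambda^4$ has norm $\sqrt6$. Hence $\ip{\eta,g\om}$ has variance at most $6n^{-3}$ for unit $\eta,\om$, and a union bound over a net of size $e^{Cn^2}$ gives \eqref{gnorm}. The entries of $\frac12\om\wedge\om$ are $\om_{ij}\om_{kl}-\om_{ik}\om_{jl}+\om_{il}\om_{jk}$, so
\begin{equation}\label{wedge}
(\tfrac12\om\wedge\om)\eta=\ip{\om,\eta}\om+\om\eta\om .
\end{equation}
Let $d_\om$ be the derivation of the exterior algebra which extends $v\mapsto\om v$. It is antisymmetric, and $d_\om\eta=\om\eta-\eta\om$ on $\Lambda^2$.

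Put $\psi(v)=\sum v_j\psi_j$ and $Q(y)=i\sum_{j<k<l}y_{jkl}\psi_j\psi_k\psi_l$ for $y\in\Lambda^3$. These matrices are Hermitian. For $O\in O(n)$, the map $\psi(v)\mapsto\psi(Ov)$ is a unitary conjugation. In particular \eqref{normal} gives $\|B(\om)\|=\sum s_a\le\sqrt n|\om|$. The anticommutation relations yield
\begin{gather}
B(\om)^2=|\om|^2+A(\om\wedge\om),\qquad Q(y)^2=\sum_jB(y_j)^2-2|y|^2,\label{squares}\\
A(v\wedge y)=\tfrac i2[\psi(v),Q(y)],\label{onethree}\\
[B(\om),B(\eta)]=2iB(d_\om\eta),\qquad[B(\om),A(U)]=2iA(d_\om U).\label{rot}
\end{gather}
For the second identity in \eqref{squares}, note that two distinct cubic monomials anticommute unless they share exactly one index.

Given a state $\rho$, we write $\ip{\cdot}=\Tr\rho(\cdot)$. Then $\ip{B(\om)}=\ip{\gamma,\om}$, $\ip{A(U)}=\ip{m,U}$ and $\|\gamma\|\le1$. With $\Gamma:=1+m$ we have $\ip{B(\om)^2}=\ip{\om,\Gamma\om}$, so $\Gamma\ge0$. By \eqref{squares}, \eqref{onethree} and the Cauchy--Schwarz inequality,
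\begin{equation}\label{cs}
\ip{m_v,y}^2\le\sum_j\ip{y_j,\Gamma y_j}\qquad(|v|=1,\ y\in\Lambda^3).
\end{equation}
Splitting a quartic operator into a linear and a cubic factor in this way is an idea of Hastings and O'Donnell \cite{HO}; related estimates are in \cite{Chr,Par}.

Finally, if $K\Phi=\la\Phi$ and $K,F$ are Hermitian, then
\begin{equation}\label{dc}
\ip{F\Phi,(\la-K)F\Phi}=\tfrac12\ip{\Phi,[F,[F,K]]\Phi}.
\end{equation}

\subsection{Large eigenvalues of the four-point function}
Fix a state. Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $m$, with orthonormal eigenvectors $\om_a\in\Lambda^2$. A primed sum runs over the indices $a$ with $\mu_a\ge20$.

\begin{lem}\label{structure}
For every state we have the following.\\
(a) $\|\sum'\mu_a\om_a^T\om_a\|\le40$. In particular $\sum'\mu_a\le20n$.\\
(b) The form $V:=m-\frac12\sum'\mu_a\,\om_a\wedge\om_a$ satisfies $|V_v|\le C$ for all unit vectors $v$.\\
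(c) $|m|^2\lesssim n+\sum'\mu_a^2\lesssim n^2$.
\end{lem}

\begin{proof}
For weights $p_a\ge0$ let $w(p)=\|\sum p_a\om_a^T\om_a\|$. For any vectors $x_a\in\R^n$ we have $|\sum p_a\om_ax_a|^2\le w(p)\sum p_a|x_a|^2$. Hence, for weights $p,q$ and a unit vector $v$,
\begin{equation}\label{triple}
\sum_bq_b\Big|\sum_ap_a\om_a\om_b\om_av\Big|^2\le w(p)\sum_ap_a\sum_bq_b|\om_b\om_av|^2\le w(p)^2w(q).
\end{equation}

(a) We switch on the eigenvectors continuously, one after another. For real $s$ with $0<s\le\#\{a:\mu_a\ge20\}$, put
$$t_a=\min(1,(s-a+1)_+),\qquad L=\mu_{\lceil s\rceil}\ge20,\qquad Z=Z(s)=w\big((t_a\mu_a)_a\big).$$
Then $w(t)\le Z/L$ and
\begin{equation}\label{gam}
\ip{\eta,\Gamma\eta}\le(1+L)|\eta|^2+\sum_bt_b\mu_b\ip{\om_b,\eta}^2.
\end{equation}
Choose a unit vector $v$ such that $u_a:=(\om_a)_v$ satisfies $\sum t_a\mu_a|u_a|^2=Z$, and let $y=\sum t_a\,u_a\wedge\om_a$. Then
$$\ip{m_v,y}=\sum_at_a\ip{m\om_a,v\wedge u_a}=Z.$$
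We have $y_j=y_j'-y_j''$, where $y'_j=\sum_at_a(u_a)_j\om_a$ and $y_j''=\sum_at_a\,u_a\wedge(\om_a)_j$. Since the $\om_a$ are orthonormal eigenvectors,
$$\sum_j\ip{y_j',\Gamma y_j'}=\sum_at_a^2(1+\mu_a)|u_a|^2\le2Z,$$
$$\sum_j|y''_j|^2\le2\sum_j\Big\|\sum_at_au_a\otimes(\om_a)_j\Big\|_{H.S.}^2=4\sum_at_a^2|u_a|^2\le4Z/L.$$
Moreover $\sum_j\ip{\om_b,y''_j}^2=|\sum_at_a\om_a\om_b\om_av|^2$. So \eqref{triple} and \eqref{gam} give
$$\sum_j\ip{y''_j,\Gamma y''_j}\le8Z+Z^3/L^2.$$
Now \eqref{cs} and $\Gamma\ge0$ imply $Z^2\le20Z+Z^3/200$. This inequality is false at $Z=40$. Since $Z(s)$ is continuous and $Z(0+)=0$, we get $Z(s)<40$ for all $s$. The bound on $\sum'\mu_a$ follows by taking the trace.

(b) If $\mu_b\ge20$, then \eqref{wedge} gives $V\om_b=-\sum'_a\mu_a\om_a\om_b\om_a$. By (a) and \eqref{triple},
$$\sump_b\mu_b|(V\om_b)_v|^2\le40^3.$$
Take $y=V_v$ in \eqref{cs}. Then $y_j=V(v\wedge e_j)$ and $\sum_j\ip{\om_b,y_j}^2=|(V\om_b)_v|^2$, so
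$$\ip{m_v,V_v}^2\le63|V_v|^2+40^3.$$
On the other hand,
$$|\ip{m_v-V_v,V_v}|=\Big|\sump_a\mu_a\ip{(V\om_a)_v,(\om_a)_v}\Big|\le40^2.$$
Thus $|V_v|^2\le40^2+(63|V_v|^2+40^3)^{1/2}$, which proves (b).

(c) By (b) we have $|V|^2\lesssim n$. Also $|\sum'\mu_a\om_a\wedge\om_a|^2\le6\sum'\mu_a^2$, and $\sum'\mu_a^2\lesssim n^2$ by (a).
\end{proof}

\subsection{Some norm estimates}
For $S=\{1,\dots,r\}$ and $U\in\Lambda^4$, let $U^S$ be the part of $U$ carried by the sets $R$ with $|R\cap S|=2$. For a pair $\alpha=(j<k)$ we write $e_\alpha=e_j\wedge e_k$ and $B_\alpha=B(e_\alpha)$.

\begin{lem}\label{norms}
For $U\in\Lambda^4$ and $\om\in\Lambda^2$ we have the following.\\
(a) $\|[B(\om),[B(\om),A(U)]]\|\lesssim\sqrt n\,\|U\|\,|\om|^2$.\\
(b) $\|A(U^S)\|\lesssim r^{3/2}\|U\|$ if $r\ge\sqrt n$.\\
(c) $\sum_\alpha[B(\om),[B(\om),B_\alpha]]^2\le Cn|\om|^4$.
\end{lem}

\begin{proof}
All these matrices are Hermitian, so it is enough to bound their expectations in an arbitrary state. We decompose $m$ as in Lemma \ref{structure}.

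(a) By \eqref{rot} we must bound $\ip{m,d_\om^2U}$. Take a singular value decomposition $\om=\sum_{k\le n}s_kv_kw_k^T$. The two derivations act either on the same index or on two different indices, so
$$\ip{V,d_\om^2U}=-\sum_ks_k^2\ip{V_{v_k},U_{v_k}}+\sum_{k,l}s_ks_l\ip{V(v_k\wedge v_l),U(w_k\wedge w_l)}.$$
Since $3|U_v|^2=\sum_j|U(v\wedge e_j)|^2\le n\|U\|^2$ for unit $v$, the first sum is $O(\sqrt n\|U\||\om|^2)$. Since $\sum_l|V(v_k\wedge v_l)|^2=3|V_{v_k}|^2\lesssim1$, the second is $O(\|U\||\om|\sum_ks_k)$, which has the same bound. For the remaining part of $m$,
$$\big|\ip{\tfrac12\om_a\wedge\om_a,d_\om^2U}\big|=\big|\ip{d_\om^2\om_a,U\om_a}+\ip{d_\om\om_a,Ud_\om\om_a}\big|\lesssim\|U\||\om||d_\om\om_a|.$$
Lemma \ref{structure}(a) gives $\sum'\mu_a|d_\om\om_a|^2\lesssim|\om|^2$, and therefore $\sum'\mu_a|d_\om\om_a|\lesssim\sqrt n|\om|$. This proves (a).

(b) Let $\Pi_k$ be the projection of $\Lambda^2$ onto the pairs with $k$ indices in $S$. Then
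$$U^S=\Pi_0U\Pi_2+\Pi_1U\Pi_1+\Pi_2U\Pi_0,\qquad |U^S|=\|\Pi_0U\Pi_2\|_{H.S.}\le r\|U\|.$$
Hence $|\ip{V,U^S}|=\frac12|\sum_{j\in S}\ip{V_j,U^S_j}|\lesssim\sqrt r|U^S|\le r^{3/2}\|U\|$. Next,
$$|\ip{\om_a,U^S\om_a}|\le3\|U\||(1-\Pi_0)\om_a|,\qquad\sump_a\mu_a|(1-\Pi_0)\om_a|^2\le\sum_{j\in S}\sump_a\mu_a|\om_ae_j|^2\le40r.$$
So the remaining part of $m$ contributes $O(\sqrt{nr}\|U\|)$, and $\sqrt{nr}\le r^{3/2}$.

(c) On $\Lambda^2$ we have $\|d_\om\|\le2|\om|$ and $\Tr d_\om^Td_\om\lesssim n|\om|^2$. The expectation in question is
$$16\Tr(d_\om^2\Gamma d_\om^2)\lesssim\Tr d_\om^4+\|d_\om\|^4\sump_a\mu_a\lesssim n|\om|^4.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{convert}}
The argument is in the spirit of the approximating Hamiltonian method \cite{Bog}. The functional
$$\mathcal F(\rho)=\Tr\rho A(g)+z\Tr(m(\rho)-L)_++z|\gamma(\rho)|^2$$
is convex, so it attains its maximum at a pure state $\rho'$, given by a unit vector $\varphi$. In this proof $\ip{\cdot}$, $\gamma$, $m$, $\mu_a$ and $\om_a$ refer to $\rho'$. Let $k$ be the number of eigenvalues $\mu_a>L$, and put
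$$B_a=B(\om_a),\qquad\Theta=\sum_{a\le k}\ip{B_a^2}=\sum_{a\le k}(1+\mu_a)\ge kL.$$
As $\Tr(m-L)_+\le\Theta$, it suffices to prove $\Theta\le3|\gamma|^2$.

Every state $\rho$ satisfies $\Tr(m(\rho)-L)_+\ge\sum_{a\le k}(\Tr\rho B_a^2-1-L)$, with equality for $\rho'$. So the maximality of $\rho'$ gives
\begin{equation}\label{stab}
\Tr\rho K+z|\gamma(\rho)-\gamma|^2\le\ip K,\qquad K:=A(g)+z\sum_{b\le k}B_b^2+2zB(\gamma).
\end{equation}
In particular $\varphi$ is a top eigenvector of $K$. Let $\tau_a=\ip{B_a^2}-\ip{B_a}^2$, and test \eqref{stab} on the normalization of $\varphi+s(B_a-\ip{B_a})\varphi$. The expectation of $B_a$ changes by $2s\tau_a+O(s^2)$. Letting $s\to0$ and using \eqref{dc}, we get
\begin{equation}\label{tau}
8z\tau_a^2\le\ip{[B_a,[B_a,K]]}.
\end{equation}

We sum over $a\le k$. The term $A(g)$ contributes $O(k)$ by Lemma \ref{norms}(a). For the other terms, let $\mathcal D=-\sum_{a\le k}d_{\om_a}^2$ on $\Lambda^2$. Then $\|\mathcal D\|\lesssim1$ by Lemma \ref{structure}(a), and $\sum_a[B_a,[B_a,B(\eta)]]=4B(\mathcal D\eta)$. Thus $2zB(\gamma)$ contributes $O(z|\gamma|^2)$. Finally,
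$$\sum_a[B_a,[B_a,B_b^2]]=4B_bB(\mathcal D\om_b)+4B(\mathcal D\om_b)B_b+2\sum_a[B_a,B_b]^2.$$
The last sum is negative semidefinite. The expectation of the first two terms is $8\ip{\Gamma\om_b,\mathcal D\om_b}\lesssim1+\mu_b$. So \eqref{tau} gives $\sum_a\tau_a^2\lesssim k/z+\Theta+|\gamma|^2$. Since $k\le\Theta/L$,
$$\Big(\sum_{a\le k}\tau_a\Big)^2\lesssim\frac{\Theta^2}{zL^2}+\frac{\Theta(\Theta+|\gamma|^2)}L\lesssim\frac{(\Theta+|\gamma|^2)^2}{L_0}.$$
For $L_0$ large we obtain $\Theta\le\sum_a\tau_a+|\gamma|^2\le\frac12(\Theta+|\gamma|^2)+|\gamma|^2$, that is, $\Theta\le3|\gamma|^2$. \qed

\section{Response to a quadratic field}\label{osc}
In this section we prove Proposition \ref{response}. We fix $\sqrt n\le r\le n/2$ and $S=\{1,\dots,r\}$. The indices $\alpha,\beta$ now run over the $D=r(n-r)$ pairs $(j,k)$ with $j\le r<k$, and we regard $\R^D$ as a subspace of $\Lambda^2$.

\subsection{An auxiliary model}
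Let $x=(x_\alpha)$ be a standard Gaussian vector in $\R^D$. On the corresponding $L^2$ space consider
$$b_\alpha=\partial/\partial x_\alpha,\qquad b_\alpha^*=x_\alpha-b_\alpha,\qquad p_\alpha=i(b_\alpha^*-b_\alpha),\qquad\cN=\sum_\alpha b_\alpha^*b_\alpha.$$
Such operators were applied to the couplings $J$ in \cite{BKM}; here they describe the external field. On the tensor product with $\mathbb C^{2^{n/2}}$ put
$$T=\sum_\alpha B_\alpha b_\alpha,\qquad X=T+T^*=B(x),\qquad P=i(T^*-T)=B(p).$$
For a frequency $\Omega>0$ and a coupling $t>0$, the auxiliary model is
$$K_t=A(g)+tX-\Omega\cN,\qquad u(t):=\la(K_t)-\la(A(g)).$$
The operator $X$ changes $\cN$ by one and is bounded by a multiple of $(\cN+1)^{1/2}$. Hence $K_t$ is self-adjoint, bounded above and has compact resolvent, and its eigenvectors lie in the domain of every power of $\cN$. This justifies the commutator computations below. Testing on functions constant in $x$, and completing the square, we find
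\begin{equation}\label{trivial}
0\le u(t)\le t^2D/\Omega.
\end{equation}
The auxiliary model dominates a static Gaussian field.

\begin{lem}\label{static}
For every $g$ we have $\e_x\la\big(A(g)+\frac t2B(x)\big)\le\la(K_t)+n\Omega$.
\end{lem}

\begin{proof}
Let $\rho(x)$ be the state proportional to $\exp\big(\Omega^{-1}(A(g)+\frac t2B(x))\big)$, with eigenvalues $q_k$ and expectation $\ip{\cdot}_x$. We use the matrix-valued function $\Phi(x)=\rho(x)^{1/2}$ as a trial vector. It is a unit vector for $\e_x\|\cdot\|_{H.S.}^2$, and $K_t$ acts on each of its columns.

Let $\tilde B=B_\alpha-\ip{B_\alpha}_x$. In an eigenbasis of $\rho(x)$,
$$(b_\alpha\Phi)_{kl}=\frac t{2\Omega}\tilde B_{kl}\frac{\sqrt{q_k}-\sqrt{q_l}}{\ln q_k-\ln q_l},\qquad
\frac{\partial\ip{B_\alpha}_x}{\partial x_\alpha}=\frac t{2\Omega}\sum_{k,l}|\tilde B_{kl}|^2\frac{q_k-q_l}{\ln q_k-\ln q_l},$$
where the quotients are extended by continuity. The square of the first quotient is at most one quarter of the second, because $\tanh s\le s$ for $s\ge0$. Gaussian integration by parts now gives
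$$0\le\Omega\ip{\Phi,\cN\Phi}\le\frac t8\,\e_x\ip{B(x)}_x.$$
Therefore $\la(K_t)\ge\ip{\Phi,K_t\Phi}\ge\e_x\ip{A(g)+\frac t2B(x)}_x$. By the Gibbs variational principle, the energy of $\rho(x)$ is within $\Omega\ln2^{n/2}$ of the largest eigenvalue.
\end{proof}

\subsection{Estimates in the ground state}\label{gs}
In this subsection $\Phi$ is a normalized top eigenvector of $K_t$, and $\ip{\cdot}$ is the expectation in $\Phi$. We take any $\delta\ge u(2t)+\Omega$ and put
$$\cL=\la(K_t)-K_t\ge0,\qquad Y=\ip X,\qquad\nu=\delta/\Omega\ge1.$$
The first lemma says that $\Phi$ contains few quanta, and that it costs little energy to remove two of them.

\begin{lem}\label{quanta}
We have $u(t)\le tY\le\delta$, $\ip\cN\le\nu$, $\ip{\cN^2}\le3\nu^2$, and
$$\sum_{\alpha,\beta}\ip{b_\alpha b_\beta\Phi,\cL b_\alpha b_\beta\Phi}\le2\delta\nu.$$
\end{lem}

\begin{proof}
The bound $u(t)\le tY$ follows from $\ip{A(g)}\le\la(A(g))$ and $\cN\ge0$. From $K_t+tX\le\la(K_{2t})$ and $\la(A(g))\le\la(K_t)$ we get
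\begin{equation}\label{forms}
tX\le\delta+\cL,\qquad\Omega\cN\le tX+\cL\le\delta+2\cL.
\end{equation}
Hence $tY\le\delta$ and $\ip\cN\le\nu$. Next we use the usual pull-through identities
$$\cL b_\beta\Phi=(tB_\beta-\Omega b_\beta)\Phi,\qquad
\cL b_\alpha b_\beta\Phi=(tB_\alpha b_\beta+tB_\beta b_\alpha-2\Omega b_\alpha b_\beta)\Phi.$$
The first gives $\sum_\beta\ip{b_\beta\Phi,\cL b_\beta\Phi}\le tY/2\le\delta/2$. The second, together with \eqref{forms}, gives
$$\sum_{\alpha,\beta}\ip{b_\alpha b_\beta\Phi,\cL b_\alpha b_\beta\Phi}\le\sum_\beta\ip{b_\beta\Phi,tXb_\beta\Phi}\le\delta\nu+\delta/2.$$
In the same way $\Omega\ip{\cN(\cN-1)}=\sum_\beta\ip{b_\beta\Phi,\Omega\cN b_\beta\Phi}\le\delta\nu+\delta$.
\end{proof}

Since $2T=X+iP$, we have $4\re\ip{T^2}=\ip{X^2}-\ip{P^2}$, and so
\begin{equation}\label{key}
Y^2\le\ip{P^2}+4|\ip{T^2}|.
\end{equation}
We estimate the two terms on the right in turn. For the first we use a sum-rule argument of the kind in \cite{PS}.

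\begin{lem}\label{momentum}
With $\xi=\sqrt n\|g\|$,
$$\ip{P^2}^2\lesssim\frac\delta{t^2}\Big[(\xi+n\Omega)(D+\nu)+t\sqrt n\,(D+\nu)^{3/2}\Big].$$
\end{lem}

\begin{proof}
We have $\cL\cN\Phi=[\cN,K_t]\Phi=-itP\Phi$. In particular $\ip P=0$. Also $[\cN,[\cN,K_t]]=tX$. By the Cauchy--Schwarz inequality for $\cL$ and by \eqref{dc},
$$t^2\ip{P^2}^2=|\ip{P\Phi,\cL\cN\Phi}|^2\le\ip{\cN\Phi,\cL\cN\Phi}\ip{P\Phi,\cL P\Phi}\le\frac\delta4\ip{[P,[P,K_t]]}.$$
Note that $|x|^2+|p|^2=4\cN+2D$ and that $|p|^2$ changes $\cN$ by at most two. So Lemma \ref{quanta} gives
$$\ip{|x|^2}+\ip{|p|^2}\lesssim D+\nu,\qquad\ip{|p|^4}\lesssim\ip{(\cN+D)^2}\lesssim(D+\nu)^2.$$
The $p_\alpha$ commute with each other and with the fermions, so Lemma \ref{norms} applies with $\om=p$. We treat the three terms of $K_t$ separately.

First, $|\ip{[P,[P,A(g)]]}|\lesssim\xi(D+\nu)$ by Lemma \ref{norms}(a).

Second, $[P,\cN]=-iX$, so $|\ip{[P,[P,\cN]]}|\le2\|P\Phi\|\|X\Phi\|\lesssim n(D+\nu)$.

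Third, $[P,x_\alpha]=-2iB_\alpha$, and the Leibniz rule gives
$$[P,[P,X]]=\sum_\alpha[P,[P,B_\alpha]]\,x_\alpha-2i\sum_\alpha(P-B_\alpha PB_\alpha).$$
Each $B_\beta$ anticommutes with exactly $n-2$ of the $B_\alpha$ and commutes with the others. So the last sum equals $2(n-2)P$, and its expectation is zero. By Lemma \ref{norms}(c), the expectation of the first sum is at most
$$C\ip{n|p|^4}^{1/2}\ip{|x|^2}^{1/2}\lesssim\sqrt n(D+\nu)^{3/2}$$
in absolute value.
\end{proof}

The next lemma is where the Gaussian law of the quartic couplings is used.

\begin{lem}\label{hessian}
There is a random variable $\Xi=\Xi(g,t,\Omega)\ge0$ with $\e\Xi\lesssim1$ such that, almost surely,
$$|\ip{T^2}|\lesssim D+n\nu+\big(\Xi\,r^{3/2}n^{5/2}\,\delta\nu\big)^{1/2}.$$
\end{lem}

\begin{proof}
Let $I=\{R\in I_n:|R\cap S|=2\}$. In $T^2$, the terms in which $\alpha$ and $\beta$ share exactly one index cancel. Hence
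\begin{equation}\label{tsq}
T^2=\sum_\alpha b_\alpha^2+\sum_{R\in I}\Psi_RC_R,\qquad C_R=\sum_{\alpha\cup\beta=R}\pm b_\alpha b_\beta,
\end{equation}
and each $C_R$ has four terms. By Lemma \ref{quanta},
\begin{equation}\label{cr}
\Big|\sum_\alpha\ip{b_\alpha^2}\Big|\le D+\nu,\qquad\sum_{R\in I}\|C_R\Phi\|^2\lesssim\nu^2,\qquad\sum_{R\in I}\ip{C_R\Phi,\cL C_R\Phi}\lesssim\delta\nu.
\end{equation}

The function $f(g)=\la(K_t)$ is convex and Lipschitz. For almost every $g$ it has, in each coordinate direction $e_R$, an expansion
$$f(g+se_R)=f(g)+sf_R+\tfrac12s^2f_{RR}+o(s^2),\qquad f_{RR}\ge0.$$
Since $f(g+se_R)\ge f(g)+s\ip{\Psi_R}$, we have $f_R=\ip{\Psi_R}$. Evaluate the inequality $K_t+s\Psi_R\le f(g+se_R)$ on the vector $\Phi+s\zeta$. The terms of order $s^2$ give
$$2\re\ip{\Phi,(\Psi_R-f_R)\zeta}\le\ip{\zeta,\cL\zeta}+\tfrac12f_{RR}.$$
Optimizing over the complex multiples $\zeta$ of $C_R\Phi$, we obtain
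\begin{equation}\label{second}
|\ip{\Psi_RC_R}-f_R\ip{C_R}|^2\le\tfrac12f_{RR}\ip{C_R\Phi,\cL C_R\Phi}.
\end{equation}
Lemma \ref{structure}(c), applied to the fermionic marginal of $\Phi$, gives $\sum_Rf_R^2\lesssim n^2$. Now \eqref{tsq}, \eqref{cr} and \eqref{second} yield the stated inequality with
$$\Xi=r^{-3/2}n^{-5/2}\sum_{R\in I}f_{RR}.$$
The distributional second derivative of a convex function dominates the pointwise one. So Gaussian integration by parts, Lemma \ref{norms}(b) and \eqref{gnorm} give
$$n^{-3}\sum_{R\in I}\e f_{RR}\le\e\sum_{R\in I}g_Rf_R\le\e\|A(g^S)\|\lesssim r^{3/2}n^{-1/2}.$$
This is the bound $\e\Xi\lesssim1$.
\end{proof}

\subsection{Proof of Proposition \ref{response}}
Let $E\ge\sqrt{r/n}$ be a parameter, and put
$$\Omega=E/n,\qquad M=E^{1/2}r^{3/4}n^{7/4},\qquad t_0=E/\sqrt M.$$
Then $M\ge rn^{3/2}$. Since $r\ge\sqrt n$, it follows that
\begin{equation}\label{mbounds}
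rn\le n^2\le M,\qquad rn/E\le M,\qquad\sqrt n\,(rn)^{3/2}\le M^{3/2}.
\end{equation}
We claim that
\begin{equation}\label{claim}
\e u(t_0)\lesssim E.
\end{equation}
For $s\ge1$ we apply \S\ref{gs} with
$$t=st_0,\qquad\delta=s^2\theta E,\qquad\theta:=1+\frac{u(2st_0)}{s^2E}.$$
Then $\nu=s^2\theta n$, $D+\nu\le2s^2\theta rn$ and $\delta/t^2=\theta M/E$. Lemma \ref{momentum} and \eqref{mbounds} give
$$\ip{P^2}^2\lesssim s^2\theta^2M\Big(\frac{\xi rn}E+rn\Big)+s^4\theta^{5/2}\sqrt{Mn}\,(rn)^{3/2}\lesssim s^4\theta^{5/2}M^2(1+\xi).$$
As $r^{3/2}n^{5/2}\delta\nu=s^4\theta^2M^2$, Lemma \ref{hessian} gives $|\ip{T^2}|\lesssim s^2\theta M(1+\Xi)^{1/2}$. By \eqref{key},
$$u(st_0)\le st_0Y\lesssim s^2E\,\theta^{5/8}(1+\xi+\Xi)^{1/4}.$$
Let $\phi(s)=\e u(st_0)/(s^2E)$. Since $\e\xi+\e\Xi\lesssim1$, H\"older's inequality gives
$$\phi(s)\le C\big(1+4\phi(2s)\big)^{5/8},\qquad s\ge1.$$
By \eqref{trivial}, $\sup_{s\ge1}\phi(s)$ is finite. The last inequality then shows that it is bounded by a universal constant. This proves \eqref{claim}.

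By \eqref{claim} and Lemma \ref{static}, $\e_x\Delta(t_0x/2)\lesssim E$. It remains to pass to a deterministic field. The function $\Delta$ is convex. It is $O(n)$-invariant, because the law of $g$ is. Hence
$$F(s_1,\dots,s_r):=\Delta\Big(\sum_{a\le r}s_a\,e_{2a-1}\wedge e_{2a}\Big)$$
is convex and invariant under permutations and sign changes. The coefficients \eqref{normal} of $x$ are the singular values of an $r\times(n-r)$ standard Gaussian matrix. Their sum is at least $|x|^2/\|x\|$, so its expectation is at least $cr\sqrt n$. By Jensen's inequality, $F(h,\dots,h)\lesssim E$ for some
$$h\ge ct_0\sqrt n=cE^{3/4}(rn)^{-3/8}.$$
By convexity the same bound holds on the cube $[-h,h]^r$. Thus $\Delta(\om)\lesssim E$ whenever $\om$ has rank at most $2r$ and $\|\om\|\le cE^{3/4}(rn)^{-3/8}$. The choice $E=\sqrt{r/n}+C\sqrt{rn}\,\|\om\|^{4/3}$ finishes the proof. \qed

\section{Concentration of the largest eigenvalue}\label{conc}
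We now combine the two propositions. Put
$$\bar\la=\e\la(A(g)),\qquad\ep(\rho)=\la(A(g))-\Tr\rho A(g),\qquad\ell(\ep)=\sqrt n+n^{3/5}\ep^{2/5}.$$

\subsection{A uniform bound on the two-point function}

\begin{lem}\label{pair}
There is an event $\mathcal A_0$ with $\pr(\mathcal A_0)\ge1-e^{-n^{3/2}}$ such that, on $\mathcal A_0\cap\{\la(A(g))\ge\bar\la-n^{-1/4}\}$, every state satisfies
$$|\gamma(\rho)|^2\lesssim\ln n\,\Big(\ell(\ep(\rho))+\big(\sqrt n\,|m(\rho)|\big)^{1/2}\Big).$$
\end{lem}

\begin{proof}
For $\om\in\Lambda^2$ and $M>0$ define
\begin{equation}\label{restricted}
F_{\om,M}=\max\big\{\Tr\rho(A(g)+B(\om)):|m(\rho)|\le M\big\}.
\end{equation}
As a function of $J$ it is $Mn^{-3/2}$-Lipschitz, and $\e F_{\om,M}\le\bar\la+\Delta(\om)$.

Let $\sqrt n\le r\le n/2$. The $n\times r$ matrices of operator norm at most one have a $\frac1{16}$-net with at most $33^{rn}$ elements. Let $\mathcal O_r$ be the set of matrices $W_1W_2^T-W_2W_1^T$ with $W_1,W_2$ in this net. They have rank at most $2r$ and norm at most $2$. We apply \eqref{gauss} to $F_{h\om,M}$ with deviation $CMn^{-3/2}\sqrt{rn}$, and take a union bound over $r$, over $\om\in\mathcal O_r$, and over $h=2^{-j}$, $M=2^k\sqrt n$ with $0\le j,k\le n$. This defines $\mathcal A_0$.

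We work on the event in the statement, and note that $n^{-1/4}\le\sqrt{r/n}$. Given a state, choose the smallest admissible $M\ge|m|$. Proposition \ref{response} gives, for all the above $r,\om,h$,
\begin{equation}\label{union}
h\ip{\gamma,\om}\lesssim\sqrt{rn}\,h^{4/3}+\ep+\sqrt{r/n}\,\big(1+|m|/\sqrt n\big).
\end{equation}

Write $\gamma=\sum s_av_a\wedge w_a$ as in \eqref{normal}, so $s_a\le1$. Some $\om\in\mathcal O_r$ differs from $\sum_{a\le r}v_a\wedge w_a$ by a matrix of norm at most $1/4$ and rank at most $4r$. By von Neumann's trace inequality,
$$\ip{\gamma,\om}\ge\sum_{a\le r}s_a-\frac14\sum_{a\le2r}s_a\ge\frac12rs_r,$$
where $s_a=0$ for $a>n/2$. Let $q_r=rs_r^2$, and suppose $q_r\ge1$. Choose $h=2^{-j}$ comparable to $c\,s_r^3(r/n)^{3/2}$, with $c$ so small that the first term on the right of \eqref{union} is absorbed by the left side. We get
$$q_r^2\lesssim n+\sqrt n\,|m|+n^{3/2}r^{-1/2}\ep.$$
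Since $r\ge q_r$, this implies $q_r\lesssim\ell(\ep)+(\sqrt n|m|)^{1/2}$. The same bound is trivial if $q_r<1$. Finally, with $r_0=\lceil\sqrt n\rceil$,
$$|\gamma|^2=\sum_as_a^2\le r_0+\sum_{k\ge0:\ 2^kr_0\le n/2}q_{2^kr_0},$$
and the last sum has $O(\ln n)$ terms.
\end{proof}

\subsection{Closing the estimates}
Lemma \ref{pair} bounds $\gamma$ in terms of $m$, and Proposition \ref{convert} bounds $m$ in terms of $\gamma$. Both are available on the event
$$\mathcal A=\mathcal A_0\cap\{\|g\|\le C_0n^{-1/2}\}\cap\{\la(A(g))\ge\bar\la-n^{-1/4}\}.$$

\begin{lem}\label{close}
On $\mathcal A$, every state satisfies $|m(\rho)|+|\gamma(\rho)|^2\lesssim\ell(\ep(\rho))\ln^2n$.
\end{lem}

\begin{proof}
Let $a_*\ge1$ be the smallest number such that $|m(\rho)|\le a_*\ell(\ep(\rho))$ for all states. It is finite. By Lemma \ref{pair}, all states satisfy
\begin{equation}\label{G}
|\gamma(\rho)|^2\le G\,\ell(\ep(\rho)),\qquad G:=C\sqrt{a_*}\ln n\ge1.
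\end{equation}
Fix a state $\rho$, and write $\ep=\ep(\rho)$ and $\tau(L)=\Tr(m(\rho)-L)_+$. Let $L\ge L_0$ with $\tau=\tau(L)>0$. Proposition \ref{convert}, with $z=L_0L^{-2}+2\ep/\tau$, gives a state $\rho'$ such that
$$\ep(\rho')+z\tau/2\le4z|\gamma(\rho')|^2.$$
Thus $y:=8|\gamma(\rho')|^2/\tau$ satisfies $y\ge1$ and $\ep(\rho')\le yz\tau$. Applying \eqref{G} to $\rho'$, we find
$$y\tau/8\le G\,\ell(yz\tau)\le Gy\,\ell(z\tau).$$
Hence $\tau\lesssim G\ell(\ep)+Gn^{3/5}(\tau/L^2)^{2/5}$, which gives
\begin{equation}\label{tail}
\tau(L)\lesssim G\ell(\ep)+G^{5/3}nL^{-4/3},\qquad L\ge L_0.
\end{equation}
Let $\mu_a$ be the eigenvalues of $m(\rho)$. If $\mu_1\ge2L_0$, then \eqref{tail} with $L=\mu_1/2$ gives $\mu_1\lesssim G\ell(\ep)+G^{5/7}n^{3/7}$. So $\mu_1\lesssim G\ell(\ep)$ in all cases. Since $\tau(L)=0$ for $L\ge\mu_1$, integrating \eqref{tail} gives
$$\sum_a(\mu_a-L_0)_+^2=2\int_{L_0}^\infty\tau(L)\,dL\lesssim G^2\ell(\ep)^2+G^{5/3}n\lesssim G^2\ell(\ep)^2.$$
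We also have $\mu^2\le(\mu-L_0)_+^2+2L_0\mu$ for $\mu\ge0$. So parts (a) and (c) of Lemma \ref{structure} give $|m(\rho)|\lesssim G\ell(\ep)$. As $\rho$ was arbitrary, $a_*\lesssim\sqrt{a_*}\ln n$. Therefore $a_*\lesssim\ln^2n$ and $G\lesssim\ln^2n$.
\end{proof}

\subsection{Proof of Theorem \ref{var}}
Let $f(J)=\la(A(g))$. This function is convex, and almost everywhere $\nabla f=n^{-3/2}m(\rho_0)$, where $\rho_0$ is a ground state. By Lemma \ref{structure}(c), $f$ is $Cn^{-1/2}$-Lipschitz. So \eqref{gauss} gives $\pr(f<\bar\la-n^{-1/4})\le e^{-c\sqrt n}$, and hence $\pr(\mathcal A^c)\lesssim e^{-c\sqrt n}$. On $\mathcal A$ we apply Lemma \ref{close} with $\ep(\rho_0)=0$. This yields
\begin{equation}\label{grad}
\Var f\le\e|\nabla f|^2\lesssim n^{-2}\ln^4n+n^{-1}e^{-c\sqrt n}\lesssim n^{-2}\ln^4n.
\end{equation}
The upper bound follows from \eqref{scale}.

For the lower bound, write $\lm=|J|\,\la_*$, where $\la_*$ depends only on $J/|J|$ and is therefore independent of $|J|$. Then
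$$\Var\lm\ge\Var\e\big[\lm\,\big|\,|J|\big]=(\e\lm)^2\frac{\Var|J|}{(\e|J|)^2}.$$
We have $\Var|J|\to1/2$ and $(\e|J|)^2\sim n^4/24$. By \eqref{he} and Fatou's lemma, $\e\lm\ge(\kappa+o(1))\sqrt n$. This gives the lower bound. \qed

\subsection{Proof of Theorem \ref{order}}
We improve the estimate of $\pr(\mathcal A^c)$ by the standard transport argument for the lower tail of a convex function. Let $t>0$, and let $J'$ be as in \eqref{t2} for the event $\{f\le\bar\la-t\}$, which we may assume has positive probability. By convexity,
$$t\le\e[f(J)-f(J')]\le\e\ip{\nabla f(J),J-J'}\le\big(\e|\nabla f|^2\big)^{1/2}\big(\e|J-J'|^2\big)^{1/2}.$$
With \eqref{t2} and \eqref{grad}, we obtain
\begin{equation}\label{lower}
\pr(f\le\bar\la-t)\le\exp(-cn^2t^2/\ln^4n),\qquad t>0.
\end{equation}
Taking $t=n^{-1/4}$ gives
\begin{equation}\label{bad}
\pr(\mathcal A^c)\le C\exp(-cn^{3/2}/\ln^4n).
\end{equation}
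By \eqref{scale} we have $\ep(\rho)\le\sqrt n\,e(\rho)$, so $\ell(\ep(\rho))\lesssim\sqrt n\,(1+n^{3/4}e(\rho))^{2/5}$. The theorem now follows from Lemma \ref{close}. \qed

\subsection{Proof of Theorem \ref{cmt}}
Consider $F=F_{0,M}$ from \eqref{restricted} with $M=C\sqrt n\ln^2n$. We always have $F\le f$, and $F=f$ on $\mathcal A$ by Lemma \ref{close}. By \eqref{gauss} and \eqref{bad}, for $0\le t\le n^{-1/4}$,
$$\pr(f\ge\bar\la+t)\le\pr(F\ge\e F+t)+\pr(\mathcal A^c)\le C\exp(-cn^2t^2/\ln^4n).$$
Together with \eqref{lower} and \eqref{scale}, this proves the upper bound.

For the lower bound we again write $\lm=|J|\la_*$. By \eqref{he}, $\la_*\ge cn^{-3/2}$ with probability at least $1/2$. Given such a value of $\la_*$, the inequality $|\lm-\e\lm|<t$ confines $|J|$ to an interval of length at most $Cn^{3/2}t$, which is $O(n^{3/4})$. With $N=\binom n4$, the density of $|J|$ at $\sqrt N+s$ is at least $ce^{-Cs^2}$ for $|s|\le\sqrt N/2$. So $|J|$ falls outside that interval with probability at least $c\exp(-Cn^3t^2)$. This completes the proof. \qed

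\end{document}
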